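# Effective Iitaka fibrations for varieties of maximal Albanese dimension in positive characteristic

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. A smooth projective variety $X$ has *maximal Albanese dimension* if its Albanese map $a:X\to A$ is generically finite onto its image. Write $P_m(X)=h^0(X,mK_X)$. We say that $|mK_X|$ *induces the Iitaka fibration* if the ratios of its sections generate the function field of the Iitaka base.

Over $\mathbb C$ there are two sharp theorems about such varieties. By Chen–Hacon [CH], building on Ein–Lazarsfeld, $P_2=1$ forces $X$ to be birational to an abelian variety. By Jiang–Lahoz–Tirabassi [JLT], $|4K_X|$ induces the Iitaka fibration. Both proofs use vanishing theorems that fail in characteristic $p$.

The best results I know in characteristic $p$ are the following.

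- Y. Zhang [YZ] proved that $|4K_X|$ is birational if $X$ is of general type and $a$ is separable. L. Zhang [Z2] gave further birationality criteria, and noted that no effective result was available for threefolds of intermediate Kodaira dimension.
- Hacon–Patakfalvi–Zhang [HPZ] proved that $\kappa(X)=0$ forces $X$ to be birational to an abelian variety. This is not effective.
- Baudin [Ba] gave effective characterizations of *ordinary* abelian varieties under Frobenius-stability hypotheses. His Theorem 4.2 gives $P_4\ge2$ when $X$ is of general type.
- Baudin–Martin [BM, Theorem 3.1] proved the characterization by $P_2$ for surfaces.

We prove both theorems in every dimension, with no separability or ordinarity hypothesis.

**Theorem.** *Let $X$ be a smooth projective variety of maximal Albanese dimension over $k$, and let $p$ be odd.*

1. *$|mK_X|$ induces the Iitaka fibration for every $m\ge4$.*
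2. *Either $X$ is birational to an abelian variety, or $P_2(X)\ge2$.*

*For $p=2$ the same holds with $m\ge5$ in (1) and $P_3$ in (2).*

For odd $p$ both bounds are optimal in every dimension at least $2$. Let $C\to E_1$ be a double cover of an elliptic curve by a genus two curve. Put $X=(C\times E_2)/(\mathbb Z/2)$, where $\mathbb Z/2$ acts on the elliptic curve $E_2$ by a nontrivial translation. The direct image of $\omega_X^m$ on $E_1$ has degree $2\lfloor m/2\rfloor$. Thus $\kappa=1$, $P_1=1$, and $|3K_X|$ gives a map of degree two on $E_1$. Products with abelian varieties give the higher-dimensional examples.

I do not obtain the bounds $4$ and $P_2$ for $p=2$. Nor do I prove the tricanonical theorem of [JLT] for varieties of general type.

**Method.** The starting point is the key idea of L. Zhang's paper on abundance [Z, §3]. Frobenius traces and the Fourier–Mukai transform generate direct images by homogeneous bundles, and these split after an isogeny. We use this to put an adjoint structure on the Iitaka base (§3). We then show that the fixed part of the twisted bicanonical systems cannot move (§§4–5), which implies the theorem (§6). Proposition 2.1 is a variant of [Z, Theorem 3.7] and [HPZ, Lemma 2.3]. Continuous generation is due to Pareschi–Popa [PP], and the idempotent argument in §5 is adapted from [BLNP].

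**Conventions.** On normal varieties, divisors are Weil divisors, and pullbacks and tensor operations on reflexive sheaves are computed on the regular locus. We write $D\succeq D'$ if $D-D'$ is $\mathbb Q$-linearly equivalent to an effective divisor. A divisor is *big* if it is $\succeq$ an ample $\mathbb Q$-divisor. Pullbacks from abelian varieties are often suppressed. $F$ denotes Frobenius and $\mathrm{Tr}:F_*\omega\to\omega$ its trace.

## 2. Sheaves on abelian varieties

Let $\Phi$ be the Fourier–Mukai equivalence [Mu], and $\Phi^0$ its zeroth cohomology sheaf. A coherent sheaf $\mathcal E$ is $IT_0$ if $H^i(\mathcal E\otimes P)=0$ for all $i>0$ and $P\in\mathrm{Pic}^0$. This property is preserved by $F_*$. If it holds, $\Phi\mathcal E$ is a vector bundle with fibres $H^0(\mathcal E\otimes P)$, and for every coherent sheaf $\mathcal G$,
$$\mathrm{Hom}(\mathcal E,\mathcal G)=\mathrm{Hom}(\Phi\mathcal E,\Phi^0\mathcal G).\tag{2.1}$$
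In particular, a nonzero map $\mathcal E\to k(x)$ is nonzero on $H^0(\mathcal E\otimes P)$ for general $P$. So $\mathcal E$ is *continuously generated*: the sections of $\mathcal E\otimes P$, with $P$ in any dense open set, generate it.

A *homogeneous bundle* is a successive extension of elements of $\mathrm{Pic}^0$. It becomes a direct sum of line bundles after an isogeny [Z, Theorem 3.5(4)].

**Proposition 2.1.** *Let $Z$ be normal and projective, and let $a:Z\to A$ be a generically finite map to an abelian variety. There are a homogeneous bundle $U$ and a map $U\to a_*\omega_Z$ that is surjective outside codimension two in $a(Z)$. The factors of $U$ lie in a closed set $V\subset\mathrm{Pic}^0(A)$ such that $pV\subset V$ and $h^0(K_Z-P)>0$ for all $P\in V$.*

*Proof.* Put $\mathcal W=a_*\omega_Z$, $g=\dim A$ and $\Psi=\Phi\circ R\mathcal Hom(-,\mathcal O_A[g])$. This anti-equivalence takes $k(x)$ to a line bundle. It matches homogeneous bundles with sheaves of finite length.

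The complexes $\mathcal K_e=\Psi(F^e_*\mathcal W)$ lie in degrees $[-g,0]$ and form a direct system. By [HP, §3.1], $\varinjlim\mathcal H^i(\mathcal K_e)=0$ for $i<0$. Between complexes in degrees $[-g,-1]$, a composite of $g$ maps that vanish on cohomology is zero. Hence the negative truncation of $\mathcal K_e$ maps to zero in $\mathcal K_{e'}$ for $e'\gg e$.

Let $\mathcal M$ be the image of $\mathcal H^0(\mathcal K_0)$ in $\varinjlim\mathcal H^0(\mathcal K_e)$. Let $V$ be the set of $P$ for which $\Psi P$ is supported in $\mathrm{Supp}\,\mathcal M$. Then $pV\subset V$ [HPZ, Notation 2.1]. Each nonzero finite-length quotient of $\mathcal M$ corresponds to a nonzero map $U\to\mathcal W$, with $U$ homogeneous and with factors in $V$.

Let $x$ be a closed point over which $a$ is finite and $Z$ is smooth. Let $\lambda:\mathcal W\to k(x)$ be nonzero. Then $\lambda\circ\mathrm{Tr}^e\ne0$ for all $e$. By the second paragraph, $\Psi\lambda$ induces a nonzero map to $\mathcal M$, hence to some finite-length quotient of $\mathcal M$. So $\lambda$ is nonzero on the image of some such $U$. By noetherianity, one finite direct sum of these bundles works for all $\lambda$. ∎

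**Lemma 2.2.** *Let $Y$ be normal and projective, with a generically finite map $b$ to an abelian variety.*

(a) *$K_Y\succeq0$.*

(b) *Let $T_Y\to\mathcal Q$ be a nonzero map to a reflexive sheaf, and let $D$ be an integral divisor with $D-\frac p{p-1}K_Y$ big. Then there is a nonzero $\mathcal O_Y$-linear map $\mathcal G\to\mathcal Q(K_Y+D)$ such that $b_*\mathcal G$ is $IT_0$.*

*Proof.* We prove (a) together with the following claim, by induction on the inseparable degree of $b$.

*If $g:Z\to Y$ is finite and purely inseparable, $Z$ is normal, and $g^*T_Y\to\mathcal Q$ is a nonzero map to a reflexive sheaf, then some $(F^{e*}\mathcal Q)(R)$ has a nonzero section, where $R\preceq\frac p{p-1}p^eg^*K_Y$.*

Let $\mathcal A\subset\Omega_Y^{\vee\vee}$ be the saturation of the subsheaf generated by invariant one-forms, and let $\mathcal F=\mathcal A^\perp$. Both $\det\mathcal A$ and $\mathcal A^\vee\otimes\det\mathcal A$ are generically globally generated. If $\mathcal F=0$, then $K_Y\sim\det\mathcal A$.

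Otherwise $b$ factors through $\rho:Y\to Y_1=Y/\mathcal F$. By [Ek], in codimension one there is a surjection $\rho^*T_{Y_1}\to F^*\mathcal F$, and
$$pK_Y\sim\rho^*K_{Y_1}+(p-1)\det\mathcal A$$
(compare [Z, Proposition 2.10]). Induction gives (a). It also gives $\det\mathcal A\preceq\frac p{p-1}K_Y$ and $\rho^*K_{Y_1}\preceq pK_Y$.

If the given map kills $g^*\mathcal F$, it factors through $g^*\mathcal A^\vee$. Take $e=0$ and $R=g^*\det\mathcal A$. If not, we obtain a nonzero map $g^*\rho^*T_{Y_1}\to F^*\mathcal Q$. The claim then follows by induction from $\rho^*K_{Y_1}\preceq pK_Y$.

For (b), choose an ample line bundle $H$ such that $b_*(\omega_Y\otimes H)$ is $IT_0$, using Fujita vanishing. The divisor $p^eD-R$ from the claim is big. After increasing $e$ we therefore get a nonzero map $H\to F^{e*}(\mathcal Q(D))$. The trace pairing is perfect at the generic point, so the induced map $F^e_*(\omega_Y\otimes H)\to\mathcal Q(K_Y+D)$ is nonzero. ∎

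**Lemma 2.3.** *Let $\Theta$ be a principal polarization. Let $C$ be an effective $\mathbb Q$-divisor whose numerical class is integral. If $\Theta-C$ is ample, then $C=0$.*

*Proof.* Otherwise, in dimension $g$, we would have $g!=\Theta^g>(\Theta-C)^g\ge g!$. ∎

## 3. The Iitaka fibration

For a generically finite map $Z\to A$, write $\bar Z$ for its Stein factorization. We need the theorem of [HPZ] for normal varieties, and follow their argument.

**Lemma 3.1.** *If $Z$ is normal and projective and $\kappa(K_Z)\le0$, then $\bar Z$ is an abelian variety.*

*Proof.* We may assume that the image of $Z$ contains $0$ and generates $A$. Take $U$ and $V$ from Proposition 2.1. A component $V'$ of $V$ of maximal dimension lies in a torsion translate of the abelian variety generated by $V'-V'$ [HPZ, Lemma 1.1]. If $\dim V'>0$, then for some $m$ the equation $P_1+\dots+P_m=0$ has infinitely many solutions in $V'$. These give infinitely many members of $|mK_Z|$, which is impossible.

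So $V$ is finite. It consists of torsion points because $pV\subset V$. Thus $U$ becomes trivial after an isogeny. Taking norms, we find that each divisor not contracted by $Z\to\bar Z$ is avoided by some pluricanonical divisor. Hence $K_{\bar Z}\sim_{\mathbb Q}0$. A normal projective variety of maximal Albanese dimension with this property is abelian [EP, Proposition 3.2]. ∎

From now on $X$ is as in the Theorem and $A=\mathrm{Alb}(X)$.

**Proposition 3.2.** *There is an abelian subvariety $B\subset A$, with quotient $A'=A/B$, such that:*

- *In the Stein factorization $X\xrightarrow{f}Y\xrightarrow{b}A'$, the map $f$ is the Iitaka fibration.*
- *The generic fibre of $\bar f:\bar X\to Y$ is a torsor under an abelian variety.*
- *$B$ acts on $\bar X$ over $Y$, with $t\in B$ covering translation by $n_0t$ for some $n_0>0$.*
- *The map $\rho:\bar X\to X_0:=Y\times_{A'}A$ is the quotient by $G=B[n_0]$.*

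*Proof.* We use Tanaka's theorem [Ta, Theorem 1.1]. Let $Z$ be a normal variety whose ground field is algebraically closed in its function field. Let $\nu:\tilde Z\to Z$ be the normalization of the reduced geometric base change. Then $\nu^*K_Z\sim K_{\tilde Z}+C$ with $C\ge0$, and $C=0$ only if $Z$ is geometrically normal. (Apply his statement to the regular locus.)

By Lemma 2.2, $\kappa(X)\ge0$. Let $Z$ be the generic fibre of a normal model of the Iitaka fibration. Then $\kappa(K_{\tilde Z}+C)=0$. By Lemma 3.1, the Stein factorization $\tilde B$ of $\tilde Z\to A$ is an abelian variety. Its image is a translate of an abelian subvariety $B$, which is defined over $k$ by Chow's rigidity theorem. Comparing dimensions proves the first assertion, and shows that $\bar Z$ is the generic fibre of $\bar f$.

The divisor $K_{\tilde Z}$ is effective and contains every exceptional divisor over $\tilde B$. A nonzero effective divisor on $\tilde B$ has positive Iitaka dimension. Hence $C$ is exceptional, and $K_{\bar Z}$ pulls back to zero on $\tilde B$. Tanaka's theorem, applied to $\bar Z$, now shows that $\bar Z$ is geometrically normal. So $\bar Z$ is a torsor under an abelian variety $B'$ over $k(Y)$, with an isogeny $B'\to B$.

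Choose an isogeny $B\to B'$ over $k(Y)$ whose composite with $B'\to B$ is multiplication by some $n_0$. This gives a rational action of $B$ on $\bar X$ covering a regular action on $a(X)$. The action is regular because $B\times\bar X$ is normal and finite over $B\times a(X)$. Finally, $\bar X/G\to X_0$ is finite and birational with normal target, so it is an isomorphism. ∎

If $Y$ is a point, the Theorem holds. Assume $\dim Y>0$. Put $S=\mathrm{Pic}^0(A')\subset\mathrm{Pic}^0(A)$, let $\pi_0:X_0\to Y$ be the projection, and fix a very ample divisor $H$ on $A'$. We have $K_X\succeq\epsilon H$ for some $\epsilon>0$.

Set-theoretically, the fibres of $\bar f$ are single $B$-orbits. So exactly one prime divisor of $\bar X$ lies over each prime divisor of $Y$. Moreover, $\bar X$ is smooth over the complement of a subset of codimension two in $Y$, in the sense that its singular locus lies over that subset.

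**Lemma 3.3.** *For some $m>0$, the system $|mK_X-H|$ is nonempty and has no fixed divisor on $\bar X$.*

*Proof.* Fix a prime divisor $T\subset\bar X$. Let $\mathcal U$ be a bundle on $A$ with a map $a^*\mathcal U\to\omega_X^l$ that is surjective at the generic point of $T$. Suppose that after isogenies and Frobenius pullbacks, $\mathcal U$ becomes $\bigoplus_i H_1\otimes P_i$, with $P_i\in\mathrm{Pic}^0$ and $H_1\sim_{\mathbb Q}tH$. We claim:

(∗) *For every rational $t'<t$, some effective divisor $\sim_{\mathbb Q}lK_X-t'H$ does not contain $T$.*

On a finite normal cover we obtain sections $s_i$ of $lK_X-H_1-P_i$ with no common zero at the generic points over $T$. Suppose $s_i\neq0$. On the generic fibre over $Y$ of the corresponding cover of $\bar X$, both $K_X$ and $H_1$ are torsion. So $P_i$ is torsion there, and hence $P_i\in S\otimes\mathbb Q$. Then $(t-t')H+P_i$ is semiample. Multiplying sections and taking the norm of a general combination proves (∗).

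Apply (∗) to the bundle $U$ of Proposition 2.1, with $l=1$ and $t=0$. Take convex combinations with an effective representative of $K_X-\epsilon H$. For some $t_1>0$ we get an effective representative of $K_X-t_1H$ with multiplicity less than $1/2$ along $T$. Every $f_*\omega_X^r$ with $r\ge0$ is nonzero. It follows that for $q=p^e\gg0$ there is a section $u$ of $qK_X-H$ with $\mathrm{ord}_Tu<q$.

The composite
$$F^e_*(U\otimes H)\longrightarrow a_*F^e_*(\omega_X\otimes H)\xrightarrow{\ \mathrm{Tr}^e(u\,\cdot)\ }a_*\omega_X^2$$
then generates $\omega_X^2$ at $T$. The filtration by powers of the diagonal ideal shows that $F^{e*}F^e_*(U\otimes H)$ is $H$ tensored with a homogeneous bundle. So (∗) applies with $l=2$ and $t=1/q$.

Thus $K_X-t_TH$ has an effective representative avoiding $T$, for some $t_T>0$. Apply this to the finitely many components of one effective representative of $K_X-\epsilon H$. ∎

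Put $\mathcal R_m=f_*\omega_X^m$.

**Proposition 3.4.** *There is an effective $\mathbb Q$-divisor $\Delta$ on $Y$ such that $N=K_Y+\Delta$ is big, $K_{\bar X}=\bar f^*N$, and the following hold.*

(a) *Every nonzero coefficient of $\Delta$ is at least $1/2$.*

(b) *Let $T$ have coefficient $0<\delta\le1$ in $\Delta$, with $\delta<1$ if $p=2$. Then there is a $\mathbb Q$-divisor $\Xi$ with coefficients in $[0,1)$ such that $T\subset\mathrm{Supp}\,\Xi\subset\mathrm{Supp}\,\Delta$ and $\pi_0^*\Xi$ is $\mathbb Q$-linearly equivalent to an integral divisor.*

(c) *For $l\ge1$ and $e\gg0$ there is a subsheaf $\mathcal I\subset\mathcal O_Y(K_Y+\lceil p^elN\rceil)$, with equality in codimension one, such that $b_*\mathcal I$ is $IT_0$ and $\mathrm{Tr}^e(F^e_*\mathcal I)\subset\mathcal R_{l+1}$.*

*Proof.* **Definition of $\Delta$.** Write $G=G_d\times G_u$, with $G_d$ diagonalizable and $G_u$ unipotent. Define a nonzero $k(X_0)$-linear map $\phi:k(X)\to k(X_0)$ as follows. First project onto the $G_d$-invariants. Then descend along a composition series of $G_u$, omitting the steps that act trivially. At each remaining step apply $\partial^{p-1}$. Here $\partial=g-1$ for a generator $g$ of $\mathbb Z/p$, or $\partial$ is the derivation generating $\alpha_p$.

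The map $\phi$ commutes with $B$. It preserves every $B(k)$-invariant fractional ideal, because such a sheaf is $B$-equivariant ($B$ is reduced).

Fix a rational canonical form on $Y$, with divisor $K_Y$. Its product with an invariant relative form is a form $\omega_0$ on $X_0$. By duality there is a unique rational canonical form $\omega$ on $X$ such that
$$\mathrm{Tr}_\rho(u\omega)=\phi(u)\,\omega_0\qquad(u\in k(X)).$$
It is $B$-invariant. The divisor of $\phi$, viewed as a section of $\omega_{\bar X/X_0}$, is effective and invariant. Write it as $\bar f^*\Delta$. Then $\mathrm{div}\,\omega=\bar f^*N$, and $N$ is big because $K_X\succeq\epsilon H$.

We use the following local form of duality. If a functional has order $d$ along a divisor with ramification index $r$, it maps $\mathfrak m^i$ onto $\mathfrak m_0^{\lfloor(i+d)/r\rfloor}$. Divisors of functionals add under composition.

**Proof of (a).** Work over a prime divisor $T\subset Y$. All the operators above preserve every $\mathfrak m^i$.

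For the projection onto the $G_d$-invariants, $1\mapsto1$ and $\mathfrak m$ maps into $\mathfrak m_0$. Hence $d=r-1$.

Now consider a unipotent step. If $r=p$, then $\partial$ is a nilpotent linear operator on each one-dimensional space $\mathfrak m^i/\mathfrak m^{i+1}$, so it vanishes there. Thus $\partial^{p-1}\mathfrak m^{2-p}\subset\mathfrak m$, which gives $d\ge2p-2$. If $r=1$, either $\partial$ is nonzero on the residue field and $d=0$, or it vanishes there and $d\ge p-1$.

Look at the lowest unipotent step with $d\neq0$. If there is one, then $\delta\ge2(p-1)/p$. If there is none, all unipotent steps have $r=1$, and $\delta=1-1/r$, where $r$ is the index of the diagonalizable step. This proves (a). It also shows that $\rho$ has ramification index one over $T$ whenever $\delta=0$.

**Proof of (b).** We are in the second case, with $r>1$. Choose a uniformizer that is a $G_d$-eigenfunction. Its eigenspace is one-dimensional over $k(X)^{G_d}$ and contains a nonzero $G_u$-invariant element $z$. So $z$ is $G$-semi-invariant and has order $1$ modulo $r$.

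Write $\mathrm{div}\,z=\rho^*\Xi_0$, so that $\Xi_0\sim_{\mathbb Q}0$. Over the generic point of $Y$ the map $\rho$ is a torsor, so $\Xi_0$ is integral there. It is also integral over prime divisors outside $\Delta$. Its fractional part is therefore $\pi_0^*\Xi$, with $\Xi$ as required.

**Proof of (c).** Using $\omega^m$, regard the direct image $\mathcal L_m$ of $\omega_X^m$ on $\bar X$ as a fractional ideal. It equals $\mathcal O(m\bar f^*N)$ on the smooth locus. It is $B(k)$-invariant, by birational invariance of pluricanonical forms.

Descent along $\pi_0$ gives $\phi(\mathcal L_{m+1})=\pi_0^*\mathcal C_m$ for a fractional ideal $\mathcal C_m$ on $Y$. These satisfy
$$\mathcal C_m\subset\mathcal R_{m+1},\qquad\mathcal R_i\,\mathcal C_m\subset\mathcal C_{m+i},\qquad\mathrm{Tr}(F_*\mathcal C_{pm})\subset\mathcal C_m.$$
The last inclusion holds because the Frobenius trace is compatible with $\mathrm{Tr}_\rho$ and with smooth pullback. The local formula gives $\mathcal C_m^{\vee\vee}=\mathcal O_Y(K_Y+\lceil mN\rceil)$.

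Let $W=H^0(mK_X-H)$ be as in Lemma 3.3. Write $p^el=im+s$ with $0\le s<m$, and set
$$\mathcal I=(W^i\mathcal C_s)(iH)\subset\mathcal C_{p^el}.$$
By Lemma 3.3, equality holds in codimension one. The graded module $\bigoplus_ib_*(W^i\mathcal C_s)$ is finitely generated over $\mathcal O_{A'}\otimes\mathrm{Sym}\,W$, so it defines a coherent sheaf on $A'\times\mathbb P(W)$. Serre and Fujita vanishing for $H\boxtimes\mathcal O(1)$ show that $b_*\mathcal I$ is $IT_0$ for $i\gg0$. ∎

## 4. A rigidity statement

Let $A_1$ be a nonzero abelian variety over $k$, with dual $S_1$. Let $\Lambda$ be ample on $S_1$, put $h=\chi(\Lambda)$, and define $E$ by $\Phi E=\Lambda^{-1}$. We recall from [Mu]:

- $E$ is an $IT_0$ bundle of rank $h$, and $h^0(E\otimes P)=1$ for all $P\in S_1$.
- $E\otimes E^\vee$ is homogeneous.
- The polarization $\lambda:S_1\to A_1$ has degree $h^2$, and $\lambda^*E\cong\Lambda'\otimes W$, where $\Lambda'\equiv\Lambda$ and $W$ is a vector space of dimension $h$.

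In this section $k'\supset k$ is any field. A homogeneous bundle on $(A_1)_{k'}$ means a successive extension of elements of $S_1(k)$.

**Proposition 4.1.** *Let $Z$ be a normal projective variety with $H^0(\mathcal O_Z)=k'$, and let $c:Z\to(A_1)_{k'}$ be finite and surjective. Put $K=K_Z$ and $L=2K+\Gamma$, with $\Gamma\ge0$ integral. Assume:*

1. *$c_*\mathcal O(K)$ is generically a quotient of a homogeneous bundle.*
2. *There are a divisor $D$, a map $\theta:E\to c_*\mathcal O(D)$ and a subspace $V\subset H^0(L-D)$ such that multiplication $E\otimes V\to c_*\mathcal O(L)$ is an isomorphism.*

*Then $Z_{\overline{k'}}$ is integral and its normalization is an abelian variety. On it, $K$ is numerically trivial and $\Gamma$ defines a principal polarization.*

*Proof.* **Step 1: $\deg c=h$ and $c_*\mathcal O(L)\cong E$.** The map $\theta$ is injective. For $P\in S_1(k)$, let $\theta_P$ span $H^0(E\otimes P)\subset H^0(D+P)$. If $u\in H^0(D+P)$, then
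$$uV\subset H^0(L+P)=\theta_PV.$$
So $u/\theta_P$ is algebraic over $k'$, hence constant. Thus $h^0(D+P)=1$. For homogeneous $U$ it follows that
$$\dim\mathrm{Hom}(U,c_*\mathcal O(D))\le\mathrm{rk}\,U=\dim\mathrm{Hom}(U,E).$$
So every map $U\to c_*\mathcal O(D)$ factors through $E$.

By duality, $c_*\mathcal O(K-L)\cong E^\vee\otimes V^\vee$. Multiplying with $\theta$ gives a nonzero map
$$c^*(E\otimes E^\vee)\to\mathcal O(D+K-L)\subset\mathcal O(D-K).$$
Since $E\otimes E^\vee$ is homogeneous, $D-K-Q$ is effective for some $Q\in S_1(k)$. By assumption (1), $c_*\mathcal O(D)$ is then generically a quotient of a homogeneous bundle. So it has the same rank as $E$, and $\dim V=1$.

**Step 2: a map to a commutative group.** Extend scalars to $\overline{k'}$. The scheme $Z$ stays irreducible but may become nonreduced. Let $\Sigma=\ker\lambda$, let $R=\mathcal O(\Sigma)^\vee$ be its group algebra, and let $\tilde Z=Z\times_{A_1}S_1$. The group scheme $\Sigma$ acts projectively on $W$, and by conjugation on $\mathrm{End}\,W$.

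Multiply the evaluation maps $c^*E\to\mathcal O(L)$ and $c^*E^\vee\to\mathcal O(K-L)$ to get $c^*(E\otimes E^\vee)\to\mathcal O(K)$. Trivialize $K$ on a small dense open set $Z^\circ$ disjoint from $\Gamma$. We obtain a $\Sigma$-equivariant map
$$v:\tilde Z^\circ\to\mathrm{End}\,W$$
whose values have rank one.

Put $\Pi=H^0(\tilde Z,L)^\vee=H^0(S_1,\lambda^*E)^\vee$. Since $2K\le L$, there is an $R$-linear map
$$\Pi\to(\mathrm{End}\,W)^{\otimes2},\qquad\mathrm{ev}_z\mapsto v(z)\otimes v(z).$$

The $\Sigma$-eigenspaces of $\Pi^\vee$ are the lines $H^0(E\otimes P)$ with $\lambda^*P$ trivial. They are spanned by nonzero sections defined on the original integral variety. Shrink $Z^\circ$ so that these finitely many sections vanish nowhere. By Nakayama's lemma, $\mathrm{ev}_z$ then generates $\Pi$ over $R$, for every scheme-valued point $z$ of $\tilde Z^\circ$.

Fix a closed point $z_0$. Put $v_0=v(z_0)$ and $\bar R=R/\mathrm{Ann}(v_0)$. Then $v(z)^{\otimes2}$ and $v_0^{\otimes2}$ are $R$-multiples of each other. Contracting one tensor factor shows that $v(z)=u(z)v_0$ for a unit $u(z)$ of $\bar R$. Moreover $u(z)\otimes u(z)$ lies in the image $R'$ of the comultiplication $R\to\bar R\otimes\bar R$. So $u$ is a $\Sigma$-equivariant map from $\tilde Z^\circ$ to the commutative affine group scheme
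$$\mathbb H=\{u\in\bar R^\times: u\otimes u\in R'\}.$$
Here $\Sigma$ maps to $\mathbb H$ through the group-like elements.

**Step 3: Borel's theorem.** For every closed point $u\in\mathbb H$, the tensor $(uv_0)^{\otimes2}$ lies in $R\cdot v_0^{\otimes2}$. It is therefore symmetric in its two $W$-factors. This says that all $2\times2$ minors of $uv_0$ vanish, so $uv_0$ has rank one.

Let $\mathbb H_0=(\mathbb H_{\rm red})^0$, and let $\Sigma_0$ be its preimage in $\Sigma$. By Borel's fixed point theorem, $\mathbb H_0$ fixes a point of $\overline{\mathbb H_0[v_0]}\subset\mathbb P(\mathrm{End}\,W)$. This point has rank one, so $\Sigma_0$ fixes a line in $W$. Hence $\Lambda'$ descends to an ample line bundle $\Theta$ on $A_3=S_1/\Sigma_0$. The isogeny $\psi:A_3\to A_1$ has degree $h\,\chi(\Theta)$.

The map $u$ induces a map from $Z^\circ$ to the finite scheme $\mathbb H/\mathbb H_0\Sigma$. It is constant on $Z^\circ_{\rm red}$. So $u$ trivializes the $\Sigma/\Sigma_0$-torsor $Z^\circ_{\rm red}\times_{A_1}A_3$. In other words, $Z^\circ_{\rm red}\to A_1$ factors through $A_3$.

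Since $\deg c=h$, we conclude that $\chi(\Theta)=1$ and that $Z$ is generically reduced and birational to $A_3$. As $Z$ satisfies Serre's condition $(S_1)$, it is integral. Its normalization is $\nu:A_3\to Z$.

**Step 4.** Duality gives $c_1(c_*\mathcal O_Z)=-\frac12c_*K$, so $c_1(E)=c_*(L-\frac12K)$. Pulling back by $\psi$ and dividing by $h$ gives
$$\Theta\equiv\tfrac32\nu^*K+\nu^*\Gamma.$$
By assumption (1), $\nu^*K$ is numerically equivalent to an effective integral divisor. The class $\Theta-\nu^*K\equiv\frac13\Theta+\frac23\nu^*\Gamma$ is ample. Lemma 2.3 gives $\nu^*K\equiv0$. ∎

## 5. The fixed part does not move

Set $j=1$ if $p$ is odd and $j=2$ if $p=2$. Put
$$L=K_Y+\lceil jN\rceil,\qquad\mathcal G=\mathcal R_{j+1}\cap\mathcal O_Y(L).$$
Proposition 3.4(c) with $l=j$ gives an $IT_0$ sheaf $\mathcal E=b_*F^e_*\mathcal I$ and a generically surjective trace map $\mathcal E\to b_*\mathcal G$. It also shows that $L\le(j+1)N$. Hence $\mathcal G=f_*\mathcal O(L_X)$, where $L_X$ is $(j+1)K_X$ minus the strict transform of $\bar f^*((j+1)N-L)$.

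By continuous generation, $|L_X+P|\neq\emptyset$ for general $P\in S$. Let $D_P$ be its fixed divisor.

**Theorem 5.1.** *For general $P\in S$, the divisor $D_P$ is independent of $P$.*

*Proof.* Let $\mathcal P$ denote the Poincaré bundle, and put
$$\mathcal V=\Phi^0(b_*\mathcal G)=\mathrm{pr}_{S*}(\mathcal O(L_X)\otimes\mathcal P).$$
Let $\mathcal D\subset X\times S$ be the divisorial part of the relative base locus. Its general fibres are the $D_P$. All its components dominate $S$, since sections could be divided by a local equation of any other component.

By the see-saw principle, $D_P\sim D+\tau(P)$ for a divisor $D$ and a homomorphism $\tau:S\to\mathrm{Pic}^0(A)$. The images of the $D_P$ in $\bar X$ miss the generic fibre of $\bar f$. Hence $\tau(S)$ is trivial on $B$, that is, $\tau(S)\subset S$. If $\tau=0$, the $D_P$ are linearly equivalent and rigid, so they coincide. Assume $\tau\ne0$.

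**Step 1: a product decomposition.** Put $M=L_X-D$. For general $P$ and $Q$, the point $R=P-\tau P+\tau Q$ is general. The inclusion
$$D_Q+|M+P-\tau P|\subset|L_X+R|$$
is an equality, because both sides have the generic dimension. Thus $D_R=D_Q$. So $\tau^2=\tau$, and $D_P$ depends only on $\tau P$.

We obtain $S=S_1\times S_2$ with $S_1=\tau(S)\neq0$. Dually, $A'=A_1\times A_2$ and $b=(b_1,b_2)$. The divisor $\mathcal D$ is pulled back from $X\times S_1$, where its class is $(\mathcal O(D)\boxtimes\Lambda)\otimes\mathcal P$ for some line bundle $\Lambda$ on $S_1$.

This $\Lambda$ is ample. Indeed, $\Lambda\otimes\mathcal P_x$ is effective for general $x\in X$. If $\Lambda$ were not ample, all these bundles would be trivial on one nonzero abelian subvariety of $S_1$. Then $X$ would map to a point of its dual, although $a(X)$ generates $A$.

Let $E$ be as in §4. By (2.1), the equation of $\mathcal D$ gives a map $\theta:E\to(b_1f)_*\mathcal O(D)$. Put $\mathcal N=(b_2f)_*\mathcal O(M)$. Multiplication gives
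$$\beta:E\boxtimes\mathcal N\to b_*\mathcal G.$$
The map $\Phi^0\beta:\Lambda^{-1}\boxtimes\Phi^0\mathcal N\to\mathcal V$ is multiplication by the equation of $\mathcal D$, so it is an isomorphism. By (2.1), the trace $\mathcal E\to b_*\mathcal G$ lifts to a map
$$\sigma:\mathcal E\to E\boxtimes\mathcal N.$$
The target is torsion-free on $A_1\times b_2(Y)$, and $\sigma\neq0$. Therefore $b(Y)=A_1\times b_2(Y)$.

**Step 2: $\sigma$ descends along Frobenius.** Let $\zeta$ be the generic point of $b_2(Y)$. Restrict all sheaves on $b(Y)$ to $A_1\times\zeta$. Put $V=\mathcal N_\zeta$ and
$$\mathcal J=\ker\big(\beta:E\otimes V\to b_*\mathcal O(L)\big).$$
This sheaf is reflexive. For general $P\in S_1$ we have $H^0(\mathcal J\otimes P)=0$, because on sections $\beta$ is multiplication by the equation of $D_P$. By continuous generation:

(†) *Every map to $\mathcal J$ from the restriction of an $IT_0$ sheaf is zero.*

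Put $\mathcal E_i=b_*F^i_*\mathcal O(K_Y+\lceil p^ijN\rceil)$. The traces $\mathcal E_i\to\mathcal E_{i-1}$ are surjective in codimension one. Since $E\otimes V$ is locally free, $\sigma$ extends from $\mathcal E$ to $\mathcal E_e$.

Suppose that $\sigma$ is defined on $\mathcal E_i$ for some $i\ge1$, with $\beta\sigma=\mathrm{Tr}^i$. We show that it factors through $\mathcal E_{i-1}$. At the generic point, the kernel of the trace consists of the exact forms. So it suffices to show that $\sigma$ kills them.

Put $n=\dim Y$ and $D'=p^ijK_Y+\Delta_{\rm red}$. We have $p^ij\ge3$, so Proposition 3.4(a) gives $\lceil p^ij\Delta\rceil\ge2\Delta_{\rm red}$. Since $p^ijK_Y$ is divisible by $p$, exterior differentiation defines a linear map
$$d:b_*F^i_*\big(\Omega_Y^{n-1}(D')\big)\to\mathcal E_i.$$
The composite $\sigma d$ takes values in $\mathcal J$.

Suppose $\sigma d\ne0$. Divide $\Omega_Y^{n-1}=T_Y(K_Y)$ by the saturated subsheaf whose generic stalk is the largest $k(Y)$-subspace killed by $\sigma d$. The reflexive hull of the quotient is $\mathcal Q(K_Y)$, with $T_Y\to\mathcal Q$ nonzero. As $\mathcal J$ is reflexive, we get a map
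$$b_*F^i_*\mathcal Q(K_Y+D')\to\mathcal J$$
that kills no nonzero $k(Y)$-subspace.

The divisor $D'-\frac p{p-1}K_Y$ is big, because $p^ij>\frac p{p-1}$, $K_Y\succeq0$ and $K_Y+\Delta$ is big. Lemma 2.2(b) gives a nonzero map $\mathcal G'\to\mathcal Q(K_Y+D')$ such that $b_*F^i_*\mathcal G'$ is $IT_0$. By (†) its image is killed, which is a contradiction.

By descending induction, $\sigma$ is defined on $\mathcal E_0=b_*\mathcal O(L)$ and splits $\beta$. So $\mathcal J$ is a quotient of $E\otimes V$. As $E$ is continuously generated, $\mathcal J=0$. Hence
$$E\otimes V\cong b_*\mathcal O(L)\quad\text{on }A_1\times\zeta.$$

**Step 3: the contradiction.** Let $Z$ be the generic fibre of $b_2$, and let $k'=H^0(\mathcal O_Z)$. We check the hypotheses of Proposition 4.1. Hypothesis (1) follows from Proposition 2.1 applied to $Y$. The sheaves $f_*\mathcal O(D)$ and $f_*\mathcal O(M)$ are nonzero and multiply into $\mathcal G$, so both have rank one. Their reflexive hulls, together with Step 2, give hypothesis (2).

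For odd $p$, take $\Gamma=\lceil\Delta\rceil|_Z$. For $p=2$, choose an effective $K'\sim K_Z+Q$ with $Q\in S_1(k)$. Twist $L$, $D$ and $E$ by $Q$, and take $\Gamma=K'+\lceil2\Delta\rceil|_Z$.

Proposition 4.1 gives the geometric normalization $\nu:A_3\to Z$, with $\nu^*K_Z\equiv0$. In both cases $\Theta=\nu^*\lceil j\Delta\rceil$ is a principal polarization. This divisor is nonzero, and it is reduced by Lemma 2.3. So some component of $\Delta$ meeting $Z$ has coefficient at most $1/j$.

Take $\Xi$ from Proposition 3.4(b). Then
$$0\ne\nu^*\Xi\le(1-\epsilon')\Theta\quad\text{for some }\epsilon'>0.$$
The class of $\nu^*\Xi$ becomes integral on $A_3\times_YX_0=A_3\times_{A'}A$. This is an abelian variety, an extension of $A_3$ by $B$. A line bundle on it whose class is rationally pulled back from $A_3$ descends to $A_3$ after a twist by $\mathrm{Pic}^0$. So the class of $\nu^*\Xi$ is already integral on $A_3$. This contradicts Lemma 2.3. ∎

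## 6. Proof of the Theorem

We have reduced to the case $\dim Y>0$, so $S\ne0$.

**Part (2).** If $h^0(L_X+P)=1$ for general $P$, then $D_P\sim L_X+P$ varies with $P$. This contradicts Theorem 5.1. By semicontinuity,
$$P_{j+1}(X)\ge h^0(L_X)\ge2.$$

**Part (1).** Fix $m\ge j+3$. Choose a dense open set $Y^\circ\subset Y$, the preimage of an open subset of $b(Y)$, with the following properties.

- The sheaves $\mathcal G$, $\mathcal R_{m-j-1}$ and $\mathcal R_m$ are invertible on $Y^\circ$, and the third is the product of the first two.
- Over $b(Y^\circ)$, the sheaf $b_*\mathcal G$ is a quotient of $\mathcal E$, and $b_*\mathcal R_{m-j-1}$ is a quotient of an $IT_0$ sheaf. This is possible by Proposition 3.4(c).
- For each $y\in Y^\circ$, the evaluation $\mathcal V\to\Phi(b_*(\mathcal G|_y))$ is surjective outside codimension two in $S$. This is possible by Theorem 5.1, since no divisorial component of the relative base locus dominates $X$.

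Let $\xi\subset Y^\circ$ be a subscheme of length two, and put $\mathcal T=b_*(\mathcal G|_\xi)$. Choosing a point of $\xi$ gives an exact sequence
$$0\to k(x')\to\mathcal T\to k(x)\to0.$$
We claim that $\mathcal V\to\Phi\mathcal T$ is generically surjective.

Otherwise its image has rank one and maps isomorphically onto $\Phi k(x)$ outside codimension two. The resulting splitting of $\Phi\mathcal T\to\Phi k(x)$ extends over $S$. It gives a nonzero map $\Phi\mathcal T\to\Phi k(x')$ that kills $\mathcal V$, and hence kills $\Phi\mathcal E$. The corresponding nonzero map $\mathcal T\to k(x')$ kills the image of $\mathcal E$. But $\mathcal E\to\mathcal T$ is surjective. This proves the claim.

Thus, for general $P\in S$, the sections of $\mathcal G\otimes P$ separate $\xi$. By continuous generation, for general $P$ the sheaf $\mathcal R_{m-j-1}\otimes P^{-1}$ has a section that vanishes at no point of $\xi$. The products of these sections lie in $H^0(Y,\mathcal R_m)=H^0(X,mK_X)$ and separate $\xi$.

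So $|mK_X|$ defines an injective and unramified morphism on $Y^\circ$. This morphism is birational onto its image, and $|mK_X|$ induces the Iitaka fibration. ∎
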